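\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ve}[1]{\mathbf{#1}}

\title{Pseudo-Ranges and the Smallest Integer Distance Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that $n$ points in the plane, not all on a line, have pairwise integer distances. The smallest possible diameter $d(n)$ of such a set is known to lie between $n^{c\log\log n}$ and $n^{c'\log\log n}$. The correct constant has been open, and so has the conjecture of Kurz and Wassermann that for large $n$ the smallest sets have all but one of their points on a line. In this paper we settle both questions. The constant is $1/\log 4$, and the conjecture is true. More precisely, up to a factor $\exp(O((\log\log n)^2))$, the number $d(n)^2$ equals the least integer having at least $n$ divisors. The proofs treat collinear points as sensors and the other points as sources, and study the reception events in Minkowski space.

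We also show that the constant doubles if no three points may be collinear.
\end{abstract}

\maketitle

\section*{Introduction}

Figures with integer side lengths are among the oldest objects of geometry. A subset of the plane is called an \emph{integer distance set} if the distance between any two of its points is an integer. On a line such sets are easy to come by. Anning and Erd\H{o}s~\cite{AE} showed that all other ones are finite, but can be arbitrarily large. Their examples either lie on a circle or consist of points on a line together with one more point.

Our subject is the smallest diameter $d(n)$ of a noncollinear integer distance set with $n$ points (see \cite[Section~5.11, Problem~8]{BMP}), and the shape of the sets that attain it.

Harborth, Kemnitz and M\"oller~\cite{HKM} proved $d(n)\le n^{c'\log\log n}$ for some constant~$c'$. For twenty years the best lower bound was the linear one of Solymosi~\cite{So03}. Then Greenfeld, Iliopoulou and Peluse~\cite{GIP} showed that an integer distance set is either very sparse or lies almost entirely on one line or circle, and deduced $d(n)\ge n^{c\log\log n}$ with a smaller constant $c>0$. Their bound has since been applied by Solymosi~\cite{So26} to the shortest distances in such sets.

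Two problems about $d(n)$ are listed as open in \cite[Section~1.2]{GIP}. The first is to find its exact asymptotics, in view of the gap between $c$ and $c'$. The second is the conjecture of Kurz and Wassermann~\cite{KW} that for large $n$, a set of diameter $d(n)$ has $n-1$ points on a line. By exhaustive computation this is true for $9\le n\le122$ (see \cite{KL,KW}). The structure theorem of~\cite{GIP} does not decide between lines and circles, and it permits an unbounded number of exceptional points.

Here we prove that
\[
  d(n)=n^{(1/\log4+o(1))\log\log n},
\]
and in fact determine $\log d(n)$ up to an error $O((\log\log n)^2)$. We also prove the conjecture, even for sets whose diameter exceeds the minimum by a factor $e^{\sqrt{\log n}}$ (see Theorem~\ref{tMain}). We do not determine $d(n)$ up to a factor $1+o(1)$, and we have not computed from which $n$ onward our proof of the conjecture applies.

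Our bound for lines involves a matrix that also appears in the work of Boutin and Kemper~\cite{BK} on pseudo-range multilateration. If sensors at positions $\ve a_i$ receive a signal at times $t_i$, they view the pairs $(t_i,\ve a_i)$ as points on a light cone in Minkowski space. The matrix $D$ of the squared intervals $(t_i-t_j)^2-\lVert\ve a_i-\ve a_j\rVert^2$ then satisfies relations in which the source does not appear. For us, the position of the source carries a denominator that may be very large, and this is what costs the constant in the earlier bounds for lines. The entries of $D$ are integers that are free of this denominator. An idea that we take from their work is to turn a relation between square roots into a polynomial by multiplying over all choices of signs. It serves in~\cite{BK} to exclude false matches. We combine it with the determinant method to show that few sensors can be at integer distance from two sources at once.

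There are three sections. The first one counts sensors on a line with one source, and points on a circle (Theorem~\ref{tOne}). The second one shows that an additional source forces a loss (Theorem~\ref{tTwo}). The last one draws the conclusions about sets of minimum diameter.

\section{One source and the divisors of an integer}\label{sOne}

In this section we count points on lines and circles. Throughout the paper, $N$ is a sufficiently large number and $L:=\log N$. All implied constants are absolute. We write $\tau(M)$ for the number of positive divisors of $M$, and set
\[
  T(x):=\max_{M\le x}\tau(M)\quad\text{for }x\ge1,\qquad T(x):=1\quad\text{for }0<x<1 .
\]
Wigert's theorem (see \cite[Theorem~317]{HW} and its proof) says that
\begin{equation}\label{eqWigert}
  \log T(x)=(\log2+o(1))\frac{\log x}{\log\log x}.
\end{equation}
By Chebyshev's estimate, for each positive integer $M$ there is a prime $p\ll\log(2M)$ not dividing $M$. We will also use that for large $x$ and $1\le y\le x$,
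\begin{equation}\label{eqT}
  \frac{T(x)}{2y}\le T(x/y)\le 2\,y^{-1/(3\log\log x)}\,T(x).
\end{equation}
Indeed, for $z\ge2$ the least integer with $T(z)$ divisors is even, and halving it loses at most half of its divisors. So $T(z)\le2T(z/2)$, which gives the first inequality. Multiplying by a missing prime shows that $T(z(\log x)^2)\ge2T(z)$ for $1\le z\le x$. Applying this $\lfloor\log y/(2\log\log x)\rfloor$ times gives the second inequality.

Now consider $m\ge2$ sensors at distinct positions $\ve a_i=(x_i,0)$ and a source at $\ve s=(0,h)$ with $h\ne0$. Assume that together they form an integer distance set of diameter at most $N$. A signal of speed $1$ sent at time $0$ arrives at the integer times $t_i:=\lVert\ve a_i-\ve s\rVert$, and
\[
  t_i^2-x_i^2=h^2\qquad(i=1,\ldots,m).
\]
For $i\ne j$, both $x_i-x_j$ and $x_i^2-x_j^2$ are integers. So the $x_i$ are rational, and in lowest terms they all have the same denominator $g$, which divides $2(x_1-x_2)$. In particular, $g\le2N$. We pass to light cone coordinates by setting
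\begin{equation}\label{eqU}
  u_i:=g(t_i+x_i)\quad\text{and}\quad M:=g^2h^2\le4N^4,\quad\text{so}\quad M/u_i=g(t_i-x_i).
\end{equation}
Then $u_i$ and $M/u_i$ are positive integers, and they are coprime to $g$ because $gx_i$ is. In particular, $M$ is an integer and the $u_i$ are divisors of it.

The matrix $D$ from \cite[Section~2]{BK} has the entries $D_{i,j}=(t_i-t_j)^2-(x_i-x_j)^2$. In our coordinates,
\begin{equation}\label{eqD}
  g^2D_{i,j}=(u_i-u_j)\Bigl(\frac M{u_i}-\frac M{u_j}\Bigr)=M\Bigl(2-\frac{u_i}{u_j}-\frac{u_j}{u_i}\Bigr),
\end{equation}
which makes the relation $\operatorname{rank}(D)\le3$ from~\cite{BK} explicit. For $i\ne j$ the strict triangle inequality shows that $D_{i,j}$ is a nonzero integer with $|D_{i,j}|\le N^2$. So the $u_i$ are distinct. The number $\gcd(u_i,u_j)\gcd(M/u_i,M/u_j)$ divides $g^2D_{i,j}$ by~\eqref{eqD}. Being coprime to $g$, it divides $D_{i,j}$, and we obtain
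\begin{equation}\label{eqGcd}
  \gcd(u_i,u_j)\cdot\gcd(M/u_i,M/u_j)\le N^2\qquad(i\ne j).
\end{equation}
The denominator $g$ has disappeared from the bound. Part~(a) of the following theorem draws the consequence, part~(b) says that little has been lost, and part~(c) shows that circles do much worse than lines.

\begin{theorem}\label{tOne}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item In the situation described above, $m\ll L^2\,T(N^2)$.
\item The situation can be realized with $m\gg L^{-8}\,T(N^2)$ sensors.
\item An integer distance set of diameter at most $N$ that lies on a circle has $O(L^2\,T(N))$ points.
\end{enumerate}
\end{theorem}

The upper bounds rest on the next result. It says that under a condition like~\eqref{eqGcd}, a large value of $M$ is a disadvantage.

\begin{prop}\label{pDivisors}
Let $A$ be a set of positive divisors of a positive integer $M$, and let $X\ge1$. Assume that $\gcd(u,v)\gcd(M/u,M/v)\le X$ for all distinct $u,v\in A$. Then
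\[
  |A|\le(1+\log_2M)^2\,T(Y),\quad\text{where}\quad Y:=\min\{M,\,4X^2/M\}\le2X .
\]
If $M$ is a square, then $T(Y)$ may be replaced by $T(\sqrt Y)^{\log_23}$.
\end{prop}

\begin{proof}
Call the prime powers $p^e$ that exactly divide $M$ its \emph{blocks}. Each block has at most $1+\log_2M$ divisors. We will find a product $M_0\le\max\{Y,1\}$ of blocks such that
\begin{equation}\label{eqM0}
  |A|\le(1+\log_2M)^2\,\tau(M_0).
\end{equation}
If $M\le2X$, then $Y=M$ and we take $M_0=M$. So assume $M>2X$, which means $Y=4X^2/M<M$. If $Y<1$, set $M_0=M_1=1$. Otherwise multiply the blocks together one at a time, let $M_1$ be the first partial product exceeding $Y$, and let $M_0$ be the one before it. In both cases $M_1>Y$ and $\tau(M_1)\le(1+\log_2M)\tau(M_0)$. Write $M=M_1M_2$.

Split $A$ into at most $\tau(M_1)$ classes according to the value of $\gcd(u,M_1)$, and consider a class with $r\ge2$ elements. If $p^e$ is a block and $p$ has the exponents $a$ and $b$ in $u$ and $v$, then its exponent in $\gcd(u,v)\gcd(M/u,M/v)$ is
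\begin{equation}\label{eqExp}
  e-|a-b| .
\end{equation}
For the blocks of $M_1$ we have $a=b$ within the class. For a block of $M_2$, each of the $e$ unit intervals in $[0,e]$ separates the exponents of at most $r^2/4$ of the $\binom r2$ pairs from the class. So the average of $|a-b|$ is at most $e\bigl(\frac12+\frac1{2r-2}\bigr)$. Taking the geometric mean of the hypothesis over all pairs yields
\[
  X\ge M_1M_2^{\frac12-\frac1{2r-2}}\ge\sqrt{MM_1}\cdot M^{-\frac1{2r-2}}>2X\cdot M^{-\frac1{2r-2}} .
\]
Hence $r\le1+\log_2M$, and~\eqref{eqM0} follows. This proves the first claim.

If $M$ is a square, then so is $M_0$. The inequality $2e+1\le(e+1)^{\log_23}$ is an equality for $e=0$ and $e=1$, so by convexity it holds for all integers $e\ge0$. Thus $\tau(M_0)\le\tau(\sqrt{M_0})^{\log_23}$, giving the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tOne}]
Part~(a) follows from Proposition~\ref{pDivisors} with $X=N^2$, using \eqref{eqT}, \eqref{eqU}, and~\eqref{eqGcd}.

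For~(b), let $M$ be the least integer with $T(N^2/L^7)$ divisors, and let $q\ll L$ be the least prime not dividing $M$. Let $p^e$ be a block of $M$. Then $p<q$, since otherwise we could replace $p$ by $q$. Also $p^{\lfloor e/2\rfloor}<q$, since otherwise $Mq/p^{\lfloor e/2\rfloor}$ would be smaller than $M$ and have more divisors. So $p^e<q^3$.

Number the blocks from $1$ to $\omega$, where $\omega\ll L$. Let $\pi_j$ be the permutation of the divisors of $M$ that replaces the exponent $a$ of $p$ by $e-a$ for each of the first $j$ blocks $p^e$. For any divisor $u$, the sequence $\pi_0(u),\ldots,\pi_\omega(u)$ leads from $u$ to $M/u$, changing by a factor less than $q^3$ in each step. Hence it meets the interval $[q^{-3}\sqrt M,q^3\sqrt M]$. Since the $\pi_j$ are bijections, this interval contains at least
\[
  \frac{\tau(M)}{\omega+1}\gg L^{-8}\,T(N^2)
\]
divisors of $M$, where we used~\eqref{eqT}. For each such divisor $u$ put a sensor at $(u-M/u,0)$, and put the source at $(0,2\sqrt M)$. The distance between them is $u+M/u$. So we have an integer distance set, and its diameter is at most $2q^3\sqrt M\ll N/\sqrt L$. For large $N$ this is less than $N$.

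To prove~(c), let the set have $m\ge3$ points. Write them as complex numbers $Rw_j^2$, where $R$ is the radius, $w_j=e^{\mathrm i\theta_j}$, $\theta_j\in[0,\pi)$, and $\theta_1=0$. With $\rho:=\mathrm iR$, the distances are
\begin{equation}\label{eqChord}
  d_{j,k}=2R\,|\sin(\theta_j-\theta_k)|=\pm\rho\Bigl(\frac{w_j}{w_k}-\frac{w_k}{w_j}\Bigr).
\end{equation}
If $\Delta$ is the area of the triangle formed by the first three points, then
\begin{equation}\label{eqR}
  R^2=(d_{1,2}d_{1,3}d_{2,3})^2/(16\Delta^2),
\end{equation}
and $16\Delta^2$ is a positive integer by Heron's formula. So $K:=\QQ(\rho)$ is an imaginary quadratic field. For $j>1$, either $\theta_j$ or $\pi-\theta_j$ is an angle of an inscribed triangle with integer sides, so $\cos\theta_j\in\QQ$. Since $\mathrm i\sin\theta_j=\rho\,d_{1,j}/(2R^2)$, all $w_j$ lie in $K$.

For each prime $p$ choose a prime ideal of $K$ above it, with normalized valuation $v_p$. Set $\mu_p:=\min_jv_p(w_j)$ and $e_p:=\max_jv_p(w_j)-\mu_p$, and define
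\[
  M:=\prod_pp^{e_p},\qquad u_j:=\prod_pp^{v_p(w_j)-\mu_p}.
\]
Assume $e_p>0$. Because $w_j\overline{w_j}=1$, the prime $p$ then splits in $K$, so $v_p$ restricts to the usual $p$-adic valuation on $\QQ$. Applying~\eqref{eqChord} to a pair with $v_p(w_j/w_k)=e_p$ gives $0\le v_p(d_{j,k})=v_p(\rho)-e_p$. With~\eqref{eqR} this implies $M\le N^3$. With~\eqref{eqChord} it implies
\[
  v_p(d_{j,k})\ge e_p-|v_p(w_j)-v_p(w_k)|\quad\text{for all }j\ne k .
\]
By~\eqref{eqExp}, therefore, $\gcd(u_j,u_k)\gcd(M/u_j,M/u_k)$ divides $d_{j,k}\le N$.

If $u_j=u_k$, then $w_j/w_k$ has valuation $0$ at the chosen prime ideals and, having norm~$1$, also at their conjugates. So it is one of the at most six units of $K$. Thus each value $u_j$ occurs at most six times, and Proposition~\ref{pDivisors} with $X=N$, together with~\eqref{eqT}, finishes the proof.
\end{proof}

\begin{ex}
The number $M$ in~\eqref{eqU} can really exceed $N^2$. Take two sensors at distance $N=4$ from each other, with $(t_1,t_2)=(2,3)$. Then $(x_1,x_2)=(-11/8,21/8)$ and $h^2=135/64$. So $g=8$, $M=135$, and $(u_1,u_2)=(5,45)$. The left side of~\eqref{eqGcd} is $5\cdot3=15$, and $D_{1,2}=-15$.
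\end{ex}

\begin{rem}
Theorem~\ref{tOne} relates to earlier work as follows.
\begin{itemize}
\item Factoring $h^2$ to produce points on a line is classical (see \cite{AE,KW}). Using only $M\le4N^4$ gives $m\le T(4N^4)$, which is in essence the bound of Kurz and Wassermann. Its logarithm is asymptotically twice that of the bound in~(a).
\item For circles, the bound $N^{O(1/\log\log N)}$ was proved in~\cite{GIP}, extending a result of Bat-Ochir on special radii. Part~(c) gives the constant $\log2$ in the exponent. We will see in Section~\ref{sMin} that this is best possible.
\item Fixing some coordinates and averaging over pairs is the argument behind the Plotkin bound for codes~\cite{Pl}. Such averaging was applied to divisors by Lenstra~\cite{Le}, and to lattice points on arcs by Cilleruelo and C\'ordoba~\cite{CC}.
\end{itemize}
\end{rem}

\section{Two sources}\label{sTwo}

We keep the sensors $\ve a_i=(x_i,0)$ and the source $\ve s=(0,h)$ from Section~\ref{sOne}, together with the numbers $g$, $M$, and $u_i$ from~\eqref{eqU}. Now we add a second source $\ve s'=(\xi,h')\ne\ve s$ with $h'\ne0$, and assume that all $m+2$ points form an integer distance set of diameter at most $N$. Its signal arrives at the times $t_i':=\lVert\ve a_i-\ve s'\rVert$.

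As before, the $x_i-\xi$ have a common denominator $g'\le2N$, and $(g'h')^2\in\ZZ$. In particular $gg'\xi\in\ZZ$. So the quartic polynomial
\begin{equation}\label{eqF}
  f(u):=(g'u^2-2gg'\xi u-g'M)^2+4g^2(g'h')^2u^2
\end{equation}
has integer coefficients, which are $O(N^{10})$. Since $2gx_i=u_i-M/u_i$, we have
\begin{equation}\label{eqSquare}
  f(u_i)=(2gg'u_it_i')^2\qquad(i=1,\ldots,m).
\end{equation}
Thus $f$ takes nonzero square values at all $u_i$. The following result shows that a second source costs more than any power of $L$, which is enough to overcome the gap between parts~(a) and~(b) of Theorem~\ref{tOne}.

\begin{theorem}\label{tTwo}
With two sources as above, $m\le e^{-\sqrt L}\,T(N^2)$.
\end{theorem}

The single condition~\eqref{eqSquare} is hard to use. However, the substitutions $u\mapsto bu$ are Lorentz boosts. They leave~\eqref{eqD} unchanged, but in general they move the roots of $f$. Since the divisors of $M$ have a product structure, this will turn one condition into many. The next proposition handles many conditions. Its proof uses the determinant method of Bombieri and Pila~\cite{BP} in the $p$-adic form due to Heath-Brown~\cite{HB}, followed by a product over signs as in \cite[Section~3]{BK}. The idea of applying the determinant method to about $\log\log N$ square roots at a time is from~\cite{GIP}.

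\begin{prop}\label{pSquares}
Let $B$ be sufficiently large, $\lambda:=\log B$, and $k:=\lceil2\log_2\lambda\rceil$. Let $f_1,\ldots,f_k\in\ZZ[z]$ have degree at most $4$ and coefficients of absolute value at most $B$. Assume that no product $\prod_{j\in I}f_j$ with $\emptyset\ne I\subseteq\{1,\ldots,k\}$ is a square in $\CC(z)$. Then there are at most $\lambda^7$ integers $z$ with $|z|\le B$ for which all $f_j(z)$ are nonzero squares.
\end{prop}

\begin{proof}
Set $J:=2^k$, so $\lambda^2\le J<2\lambda^2$. For each $z$ as in the statement, the numbers $\sqrt{f_j(z)}$ are positive integers not exceeding $B^3$. So we can choose a prime $p\ll k\lambda$, hence $p\le\lambda^2$, that does not divide $2\prod_j\sqrt{f_j(z)}$. Sort the $z$ into classes according to this prime and to the residue of $z$ modulo $p$. There are at most $\lambda^4$ classes, so it suffices to show that each class $Z$ has at most $\lambda^3$ elements.

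Fix $z_0\in Z$. Since $p$ is odd and $f_j(z_0)$ is the square of a $p$-adic unit, the binomial series provides $\sigma_j\in\ZZ_p[[y]]$ with $\sigma_j(y)^2=f_j(z_0+y)$. For $z\in Z$ the series converges at $y=z-z_0\in p\ZZ$, and its value is one of the two integers $\pm\sqrt{f_j(z)}$. For $I\subseteq\{1,\ldots,k\}$ set $\sigma_I:=\prod_{j\in I}\sigma_j$, and form the integer matrix
\[
  E:=\bigl(\sigma_I(z-z_0)\bigr)_{z\in Z,\ I\subseteq\{1,\ldots,k\}},
\]
which has $J$ columns.

Consider a $J\times J$-minor of $E$. Its absolute value is at most $(JB^{3k})^J$. Now expand each column as a series in the powers $(z-z_0)^\nu$, and expand the minor by multilinearity. A term vanishes unless the exponents $\nu$ chosen in the $J$ columns are distinct. So the minor is divisible by $p^{0+1+\cdots+(J-1)}=p^{J(J-1)/2}$. For large $B$,
\[
  p^{(J-1)/2}\ge3^{(\lambda^2-1)/2}>JB^{3k},
\]
so the minor is zero. Hence $\operatorname{rank}(E)<J$, which also holds trivially if $|Z|<J$. We obtain $c_I\in\QQ$, not all zero, such that
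\begin{equation}\label{eqRelation}
  \sum_Ic_I\,\sigma_I(z-z_0)=0\quad\text{for all }z\in Z .
\end{equation}

With indeterminates $y_1,\ldots,y_k$, the product
\[
  \prod_{\varepsilon_1,\ldots,\varepsilon_k=\pm1}\ \sum_Ic_I\prod_{j\in I}\varepsilon_jy_j
\]
is even in each $y_j$. So it is a polynomial of degree at most $kJ/2$ in the $y_j^2$. Substituting $f_j(z)$ for $y_j^2$ gives a polynomial $\Phi(z)$ of degree at most $2kJ\le\lambda^3$, which vanishes on $Z$ by~\eqref{eqRelation}. By the hypothesis and Kummer theory, the $J$ products $\prod_{j\in I}\sqrt{f_j}$ are linearly independent over $\CC(z)$. So $\Phi$ is a product of nonzero elements of the field $\CC(z)(\sqrt{f_1},\ldots,\sqrt{f_k})$. Therefore $\Phi\ne0$, and $|Z|\le\lambda^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tTwo}]
Let $A:=\{u_1,\ldots,u_m\}$. By~\eqref{eqWigert},
\begin{equation}\label{eqLog4}
  \log T(N^2)=(\log4+o(1))\,L/\log L .
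\end{equation}
We distinguish three cases.

\emph{Case 1: $\ve s'=(0,-h)$ is the mirror point of $\ve s$.} Then $2h$ is an integer, so the integer $M=(gh)^2$ is a square. Proposition~\ref{pDivisors} with $X=N^2$ gives
\[
  m\ll L^2\,T(2N)^{\log_23}=\exp\bigl((\log3+o(1))\,L/\log L\bigr),
\]
and the claim follows from~\eqref{eqLog4}.

\emph{Case 2: $M>N^2\exp(L^{2/3})$.} Then Proposition~\ref{pDivisors} and~\eqref{eqT} give
\[
  m\ll L^2\,T\bigl(4N^2\exp(-L^{2/3})\bigr)\ll L^2\exp\Bigl(-\frac{L^{2/3}}{4\log L}\Bigr)\,T(N^2),
\]
which again suffices.

\emph{Case 3: $\ve s'\ne(0,-h)$ and $M\le N^2\exp(L^{2/3})$.} By~\eqref{eqF}, the polynomial $f/g'^2$ is the product of the two quadratics
\[
  u^2-2g(\xi\pm\mathrm ih')u-M .
\]
They do not vanish at $0$, and since $h'\ne0$ they have no common root. Their discriminants $4g^2\bigl((\xi\pm\mathrm ih')^2+h^2\bigr)$ are nonzero because $(\xi,h')\ne(0,\pm h)$. So $f$ has four distinct nonzero roots. Let $\alpha$ be one of largest absolute value. In a product of polynomials $f(bz)$ with distinct positive integers $b$, the factor with the smallest $b$ has the simple root $\alpha/b$, and the roots of all other factors have smaller absolute value. So no such nonempty product is a square in $\CC(z)$.

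Take $B:=N^{30}$, and let $\lambda$ and $k$ be as in Proposition~\ref{pSquares}. Then $k\ll\log L$ and $1+\log_2M\le\lambda$. By collecting blocks of $M$ until their product has at least $\sqrt{\tau(M)}$ divisors, we find a coprime factorization $M=M_1M_2$ such that the numbers $\tau_i:=\tau(M_i)$ satisfy
\begin{equation}\label{eqSplit}
  \tau_1\tau_2=\tau(M),\qquad \sqrt{\tau(M)}/\lambda\le\tau_2\le\sqrt{\tau(M)} .
\end{equation}
Each element of $A$ is uniquely a product $bz$ with $b\mid M_1$ and $z\mid M_2$. For $z\mid M_2$, let $r_z$ be the number of $b\mid M_1$ with $bz\in A$, so $m=\sum_zr_z$.

If $b_1,\ldots,b_k$ are distinct divisors of $M_1$, the polynomials $f(b_jz)$ have coefficients $O(N^{26})$, so Proposition~\ref{pSquares} applies to them. By~\eqref{eqSquare}, at most $\lambda^7$ divisors $z$ of $M_2$ satisfy $b_jz\in A$ for all $j$. Double counting, as in the theorem of K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST}, gives
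\[
  \sum_z\binom{r_z}k\le\lambda^7\binom{\tau_1}k,\quad\text{hence}\quad\sum_z\max\{r_z-k,0\}^k\le\lambda^7\tau_1^k .
\]
Using H\"older's inequality, then~\eqref{eqSplit}, and then $\lambda^2\le2^k$, we get
\[
  m\le k\tau_2+\lambda^{7/k}\tau_1\tau_2^{1-\frac1k}
  \le k\sqrt{\tau(M)}+\lambda^{8/k}\tau(M)^{1-\frac1{2k}}
  \le(k+16)\,\tau(M)^{1-\frac1{2k}} .
\]
In the present case, \eqref{eqT} shows that $\tau(M)\le2\exp(L^{2/3})\,T(N^2)$. So
\[
  m\ll k\exp\Bigl(L^{2/3}-\frac{\log T(N^2)}{2k}\Bigr)\,T(N^2).
\]
By~\eqref{eqLog4} we have $\log T(N^2)/(2k)\gg L/(\log L)^2$, and the theorem follows.
\end{proof}

\section{Sets of minimum diameter}\label{sMin}

So far our points have been on a line or circle, with at most two exceptions. To pass to arbitrary sets we use the structure theorem of Greenfeld, Iliopoulou and Peluse \cite[Theorem~1.1]{GIP}: \emph{if $S\subset[-N,N]^2$ is an integer distance set, then either $|S|\ll(\log N)^{O(1)}$, or there is a line or circle containing all but $O((\log\log N)^2)$ points of $S$.} After a translation, this applies to every integer distance set of diameter at most $N$.

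Let $s(N)$ be the largest size of a noncollinear integer distance set in the plane with diameter at most $N$. Let $H(n)$ be the least positive integer with at least $n$ divisors.

\begin{theorem}\label{tMain}
For all sufficiently large $N$ and $n$, the following statements hold.
\begin{enumerate}[label=(\alph*)]
\item $(\log N)^{-8}\,T(N^2)\ll s(N)\ll(\log N)^2\,T(N^2)$.
\item $\log d(n)=\frac12\log H(n)+O((\log\log n)^2)$, and
\[
  d(n)=n^{(1/\log4+o(1))\log\log n}.
\]
\item Every noncollinear integer distance set with $n$ points and diameter at most $e^{\sqrt{\log n}}\,d(n)$ has exactly $n-1$ points on a line. In particular, this is true for every such set of minimum diameter.
\item The smallest diameter of an integer distance set with $n$ points, no three of them collinear, is $n^{(1/\log2+o(1))\log\log n}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By~\eqref{eqWigert}, both $T(N)$ and $T(N^2)$ grow faster than every power of $L$. A noncollinear set has a point outside any given line, and this can serve as the source. So the upper bound in~(a) follows from the structure theorem and Theorem~\ref{tOne}(a) and~(c). The lower bound is Theorem~\ref{tOne}(b).

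For~(b), set $N:=d(n)$, which tends to infinity with $n$. A noncollinear set with at least $n$ points has a noncollinear subset with $n$ points, so $s(N-1)<n\le s(N)$. By~(a) and~\eqref{eqT},
\begin{equation}\label{eqN}
  L^{-8}\,T(N^2)\ll n\ll L^2\,T(N^2).
\end{equation}
With~\eqref{eqLog4} this gives $\log n\sim(\log4)L/\log L$. Hence $\log\log n\sim\log L$ and $L\sim\log n\log\log n/\log4$, which is the second claim in~(b). Now set $y:=\exp(30(\log L)^2)$. Applying~\eqref{eqT} with $x=N^2$ and with $x=N^2y$ yields
\[
  T(N^2/y)\le L^{-9}\,T(N^2)\quad\text{and}\quad T(N^2y)\ge L^9\,T(N^2).
\]
So $T(N^2/y)<n\le T(N^2y)$ by~\eqref{eqN}. This means $N^2/y<H(n)\le N^2y$, which proves the first claim.

To prove~(c), let $S$ be a set as in the statement, and now let $N$ be its diameter. By~(b) we have $L\sim\log d(n)$ and $\log n=o(L)$. The lower bound in~\eqref{eqN}, applied to $d(n)$, and~\eqref{eqT} show that
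\[
  n\gg L^{-8}\,T(d(n)^2)\gg L^{-8}e^{-2\sqrt{\log n}}\,T(N^2).
\]
Therefore $n/2>e^{-\sqrt L}\,T(N^2)$ for large $n$. In particular, $n$ exceeds any fixed power of $L$, so by the structure theorem some line or circle contains at least $n/2$ points of $S$. By Theorem~\ref{tOne}(c) and~\eqref{eqWigert}, a circle contains at most $T(N^2)^{1/2+o(1)}$ of them, so we have a line. By Theorem~\ref{tTwo}, at most one point of $S$ lies outside this line. Since $S$ is not collinear, exactly one does.

Finally we prove~(d). If a set as in~(d) has diameter $N$, the structure theorem and Theorem~\ref{tOne}(c) give $n\ll L^2\,T(N)$. By~\eqref{eqWigert} this implies $L\ge(1/\log2-o(1))\log n\log\log n$.

The opposite inequality comes from a classical construction (compare \cite{AE,HKM}). Let $r:=\lceil\log_2n\rceil$, and let $M$ be the product of the first $r$ primes that are congruent to $1$ modulo $4$. By the prime number theorem in arithmetic progressions, $\log M\sim r\log r$. There are $2^{r+2}$ Gaussian integers $\alpha$ with $|\alpha|^2=M$. Their squares are $2^{r+1}\ge n$ distinct points on a circle of radius $M$, and
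\[
  |\alpha^2-\beta^2|=|\alpha\overline\beta-\overline\alpha\beta|=2\,|\operatorname{Im}(\alpha\overline\beta)|\in\ZZ .
\]
Any $n$ of them form a set as in~(d), with diameter at most $2M=n^{(1/\log2+o(1))\log\log n}$.
\end{proof}

The theorem also has a consequence in higher dimensions. Let $d(\ell,n)$ be the smallest diameter of $n$ points that affinely span $\RR^\ell$ and have pairwise integer distances. Kurz and Laue conjectured that $d(\ell,n-2+\ell)\le d(2,n)$ for all $\ell\ge2$ (part~(e) of the conjecture in~\cite{KL}). They proved that $d(\ell,n-2+\ell)$ is at most the diameter of any planar integer distance set with $n$ points, exactly $n-1$ of which lie on a line. So Theorem~\ref{tMain}(c) gives the following.

\begin{cor}
There is an $n_0$ such that $d(\ell,n-2+\ell)\le d(2,n)$ for all $n\ge n_0$ and all $\ell\ge2$.
\end{cor}

\begin{rem}
Some lower bound on $n$ is needed in Theorem~\ref{tMain}(c). For $n=4$, $7$, and $8$, the minimum diameter is attained by sets with $n-2$ points on one line and two points on a parallel line (see~\cite{KL}). The values of $n$ between $123$ and the threshold of our theorem remain undecided.
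\end{rem}

\end{document}
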